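# On the stability of optimal mappings under the Ma–Trudinger–Wang condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how the optimal mapping from a fixed source depends on an arbitrary target measure. For the quadratic cost it was recently shown that the best Hölder exponent in the Wasserstein distance is $1/3$, and not $1/2$ as had been conjectured. We prove that if the cost satisfies the condition (A3) of Ma, Trudinger and Wang, and the domains and the source density satisfy suitable convexity conditions, then the square root estimate holds up to a logarithmic factor, and the potential is a Lipschitz function of the target. The result applies to the reflector problem, and its proof to the round sphere. The exponent $1/2$ cannot be improved for any cost, and every exponent above $1/3$ fails for some source when the weak form of (A3) is violated.

## §1. Introduction

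The condition (A3) was introduced by Ma, Trudinger and Wang [MTW] to prove that optimal mappings between smooth densities are smooth. Loeper [L1] and Trudinger and Wang [TW1] then showed that it gives continuous mappings for bounded densities. Its degenerate form A3w is necessary for continuity [L1] and, on suitable domains, sufficient [FKM]. In all these results the target has a positive density on a $c$-convex set. If the target has disconnected support, the mapping is discontinuous for every cost. One can still ask for a modulus of continuity of the mapping as a function of the target. In this paper we show that (A3) governs this question too, and that it yields a better exponent than is possible for the quadratic cost.

Let $\Omega,\Omega^*$ be bounded smooth domains in $\mathbb R^n$, $n\ge2$, and let the cost $c$ be smooth near $\overline\Omega\times\overline{\Omega^*}$. We fix a probability measure $\rho=f\,dx$ on $\Omega$, with $f$ smooth and positive on $\overline\Omega$. For a probability measure $\nu$ on $\overline{\Omega^*}$, the potentials $(u,v)$ maximize $\int u\,d\rho+\int v\,d\nu$ under the constraint
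$$F(x,y):=c(x,y)-u(x)-v(y)\ge0. \tag{1.1}$$
We normalize $u$ by $\int u\,d\rho=0$. It is then unique and semi-concave, and the optimal mapping $T$ is given a.e. by
$$Du(x)=c_x(x,Tx). \tag{1.2}$$
We write $W_p$ for the Wasserstein distances and $\|\cdot\|$ for the norm of $L^2(\rho)$. Our main result is the following.

**Theorem 1.** *Suppose that $c$ satisfies (A1)–(A3), that $\Omega$ and $\Omega^*$ are uniformly $c$-convex with respect to each other, and that $f$ satisfies (D). Let $\nu_0,\nu_1$ be any two probability measures on $\overline{\Omega^*}$, with potentials $u_0,u_1$ and optimal mappings $T_0,T_1$. Then, with $W_2=W_2(\nu_0,\nu_1)$,*
$$\|u_0-u_1\|\le C\,W_2, \tag{1.3}$$
$$\|T_0-T_1\|\le C\,W_2^{1/2}\,[\log(2+1/W_2)]^{3/4}, \tag{1.4}$$
*where $C$ depends only on $c,\Omega,\Omega^*$ and $f$.*

In particular the estimate
$$\|T_0-T_1\|\le C\,W_2^{\alpha}\qquad\text{for all }\nu_0,\nu_1 \tag{1.5}$$
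holds for every $\alpha<1/2$. The next theorem shows that the exponent is optimal and that a condition like (A3) is needed.

**Theorem 2.** *Suppose that $c$ satisfies (A1) and (A2).*

*(i) The estimate (1.5) is false for $\alpha>1/2$.*

*(ii) If A3w fails at $(x_0,y_0)$, then $x_0,y_0$ have arbitrarily small uniformly $c$-convex neighbourhoods $\Omega,\Omega^*$ on which (1.5) is false for every $\alpha>1/3$ and every smooth positive $f$.*

For the quadratic cost, Ambrosio observed that the square root estimate holds when $T_0$ is Lipschitz, and Gigli showed that the exponent $1/2$ cannot be improved; see [G]. An extension to general costs under the Ma–Trudinger–Wang condition is given in [GMT], again assuming that one of the two solutions is regular. Estimates for arbitrary targets began with Berman [Be] and with [MDC]. The exponent $1/6$, in terms of $W_1$, was obtained in [DM], and on Riemannian manifolds in [KLM]. Letrouit conjectured that (1.5) holds with $\alpha=1/2$ for the uniform measure on a convex body. This was disproved in [O], where it is shown that the optimal exponent is $1/3$. We know of no earlier case, in dimension $n\ge2$, where (1.5) was established with $\alpha>1/3$.

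In §2.9 we deduce estimates in $W_p$ for $1\le p\le 2$, and treat the reflector problem and the round sphere. For example, (1.3) and (1.4) hold for the squared distance and the volume measure on $\mathbb{RP}^n$, for all targets. We do not know whether the logarithm in (1.4) can be removed, or whether (D) is needed.

The conditions on the cost are the following.

(A1) The maps $y\mapsto c_x(x,y)$ on $\overline{\Omega^*}$ and $x\mapsto c_y(x,y)$ on $\overline\Omega$ are injective.

(A2) $\det c_{x,y}\ne0$ on $\overline\Omega\times\overline{\Omega^*}$.

Define $y(x,p)$ by $c_x(x,y)=p$, and put $A(x,p)=c_{xx}(x,y(x,p))$.

(A3) There is $c_0>0$ such that, whenever $\xi\perp\eta$,
$$A''(\xi,\eta):=D_{p_kp_l}A_{ij}\,\xi_i\xi_j\eta_k\eta_l\le-c_0|\xi|^2|\eta|^2. \tag{1.6}$$

The case $c_0=0$ is A3w. The expression $A''$ is a tensor, and it is symmetric under the exchange of $x$ and $y$ [KM1]. Uniform $c$-convexity means that the sets $c_y(\Omega,y)$ and $c_x(x,\Omega^*)$ are uniformly convex for all $y\in\overline{\Omega^*}$ and $x\in\overline\Omega$. The condition on the density is:

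(D) There is $N>n$ such that, for each $y$, the function $(|\det c_{x,y}|/f)^{1/N}$ is convex in the coordinates $q=c_y(x,y)$.

Since $f/|\det c_{x,y}|$ is the density of $\rho$ in these coordinates, (D) holds whenever this density is log-concave.

The obstruction to the square root estimate is a long thin set which is sent to one point and across which $T$ jumps. A small displacement of the point moves the mass of the set from one end to the other. Under (A3) such a set is short. To use this for general targets we join $\nu_0$ to $\nu_1$ by smooth densities and estimate the linearized equation, which is introduced in §2.1. In §2.2 we obtain barriers from (A3), and in §2.3 an integral inequality. The two main steps are in §2.4 and §2.5. We construct a weight which measures the length of the sections of $u$, and show that its reciprocal bounds the resolvent of the Hessian of $u$. These are combined in §2.6, and Theorem 1 follows in §2.7. Theorem 2 is proved in §2.8.

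## §2. Proofs of the theorems

**2.1. The linearized operator.** The hypotheses of Theorem 1 are unchanged by smooth changes of coordinates in $x$ or in $y$. Taking $c_y(\cdot,y_1)$ and $c_x(x_1,\cdot)$ as coordinates, for some fixed $x_1,y_1$, we may assume that both domains are convex. The letters $C$ and $\kappa$ denote large and small positive constants which never depend on the target. We write $\gamma$ for the outer normal of $\Omega$, and $d$ for the distance to $\partial\Omega$.

In §§2.1–2.6 the target has a smooth positive density on $\overline{\Omega^*}$. By the global regularity theorem of [TW2], $u$ and $v$ are then smooth up to the boundary, $T:\overline\Omega\to\overline{\Omega^*}$ is a diffeomorphism, and
$$w=A(x,Du)-D^2u$$
is positive definite. We use this theorem only qualitatively. The uniform bounds at our disposal are $|Du|\le C$, $0\le F\le C$ and, by the divergence theorem, $\int_\Omega\operatorname{tr}w\le C$.

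Put
$$\Gamma^k_{ij}=D_{p_k}A_{ij}(x,Du),\qquad \nabla^2_{ij}\varphi=D_{ij}\varphi-\Gamma^k_{ij}D_k\varphi .$$
Thus $\nabla^2\varphi(x)$ is the ordinary Hessian in the coordinates $q=c_y(\cdot,y)$, with $y=Tx$ frozen. This is the connection of Kim and McCann [KM1].

We identify a function $\psi$ on $\overline{\Omega^*}$ with $\psi\circ T$ on $\overline\Omega$, and define
$$\xi_\psi=w^{-1}D(\psi\circ T),\qquad L\psi=f^{-1}\operatorname{div}(f\xi_\psi),\qquad \mathcal E(\varphi,\psi)=\int w(\xi_\varphi,\xi_\psi)\,d\rho .$$
Then
$$\int\varphi L\psi\,d\rho=-\mathcal E(\varphi,\psi)+\int_{\partial\Omega}\varphi f\,\xi_\psi\cdot\gamma .$$
For the quadratic cost and nondegenerate densities, this operator was used to study dependence on the data in [L3, CDK].

Let $\hat\psi(x,p)=\psi(y(x,p))$. Differentiating (1.2) gives $c_{x,y}DT=-w$, so that
$$\xi_\psi=-D_p\hat\psi(x,Du). \tag{2.1}$$
In particular $|\xi_\psi|$ is comparable to $|D_y\psi|\circ T$. Since $\hat\psi(x,c_x(x,y))$ does not depend on $x$, we have $\hat\psi_{x_j}+\hat\psi_{p_l}A_{lj}=0$. Differentiating this identity in $p_k$, and (2.1) in $x_j$, we obtain for $\xi=\xi_\psi$
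$$B^k_j:=D_j\xi^k+\Gamma^k_{ij}\xi^i=\hat\psi_{p_kp_l}w_{lj}. \tag{2.2}$$
The matrix $B$ is the product of a symmetric matrix and a positive definite one. Hence its eigenvalues are real, and $\operatorname{tr}B^2\ge(\operatorname{tr}B)^2/n$. With $V(x,y)=\log(|\det c_{x,y}|/f)$, the trace of (2.2) gives
$$L\psi=\operatorname{tr}(D^2_p\hat\psi\,w)-\xi_\psi\cdot V_x(x,Tx). \tag{2.3}$$

We shall need a Sobolev inequality. It plays the role which the Brascamp–Lieb inequality has in [DM]. If $\psi$ is Lipschitz with median zero in $\Omega$, then
$$\|\psi\|^2_{L^{2n/(n-1)}(\Omega)}\le C\,\mathcal E(\psi,\psi). \tag{2.4}$$
To see this, let $I=\int_\Omega|\psi||D\psi|$. The Sobolev and trace inequalities in $W^{1,1}$, applied to $\psi|\psi|$, bound both the left side of (2.4) and $\int_{\partial\Omega}\psi^2$ by $CI$. An integration by parts then gives $\int\psi^2\operatorname{tr}w\le CI$. As $|D\psi|^2\le\operatorname{tr}w\cdot w(\xi_\psi,\xi_\psi)$, the Schwarz inequality yields $I^2\le CI\,\mathcal E(\psi,\psi)$, and (2.4) follows.

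**2.2. Barriers given by (A3).** Splitting $\eta$ into its components along and orthogonal to $\xi$, we get from (1.6)
$$A''(\xi,\eta)\le-\kappa|\xi|^2|\eta|^2+C_0(\xi\cdot\eta)^2\qquad\text{for all }\xi,\eta. \tag{2.5}$$
We choose $C_0$ so that this also holds with $x$ and $y$ exchanged, and set
$$G=(1-e^{-C_0F})/C_0 .$$
The following lemma is a differential form of the geometric property of (A3) used in [L1] and [TW1, §2.2]. Similar exponential barriers appear in [JTY].

**Lemma 1.** *Let $x_0\in\overline\Omega$ and $y\in\overline{\Omega^*}$. Then, at a point $x$,*
$$\nabla^2G(\cdot,y)\le w-\kappa|y-Tx|^2I, \tag{2.6}$$
$$L\,G(x_0,\cdot)\le C-\kappa|x-x_0|^2\operatorname{tr}w, \tag{2.7}$$
$$\xi_{G(x_0,\cdot)}\cdot\gamma\ge\kappa\,d(x_0)\qquad\text{if }x\in\partial\Omega. \tag{2.8}$$

*Proof.* Let $\varphi=F(\cdot,y)$, $p=Du(x)$ and $p'=c_x(x,y)$. Then $D\varphi=p'-p$ and
$$\nabla^2\varphi=w+A(x,p')-A(x,p)-D_pA(x,p)(p'-p).$$
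The segment $[p,p']$ lies in $c_x(x,\overline{\Omega^*})$. By Taylor's formula and (2.5),
$$\nabla^2\varphi\le w-\kappa|p'-p|^2I+C_0\,D\varphi\otimes D\varphi .$$
This gives (2.6), since $0\le F\le C$.

Now exchange $x$ and $y$. The matrix $c_{yy}-D^2v$ at $Tx$ equals $w^{-1}$ in the coordinates $p=c_x(x,\cdot)$. Hence $\psi=G(x_0,\cdot)$ satisfies $D^2_p\hat\psi\le w^{-1}-\kappa|x-x_0|^2I$. As $|\xi_\psi|\le C$, (2.7) follows from (2.3).

Finally, by (2.1), the differential of $q=c_y(\cdot,Tx)$ sends $\xi_\psi(x)$ to $e^{-C_0F(x_0,Tx)}(q(x)-q(x_0))$. The convex set $q(\Omega)$ contains the ball of radius $\kappa d(x_0)$ about $q(x_0)$. This proves (2.8). ∎

**2.3. An integral inequality.** The next lemma is a weighted Bochner formula. It is an infinitesimal form of displacement convexity along generalized geodesics; compare [AGS], and [S] for the sphere.

**Lemma 2.** *Let $\psi$ be smooth, with $\xi=\xi_\psi$ tangent to $\partial\Omega$. Let $\omega$ be positive, Lipschitz and semi-concave on $\overline\Omega$, and let $\nabla^2\omega$ be its almost everywhere defined Hessian. Then*
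$$-\int\nabla^2\omega(\xi,\xi)\,d\rho\le2\int L\psi\,(\xi\cdot D\omega)\,d\rho+C\int\omega\,\big[(L\psi)^2+w(\xi,\xi)\big]\,d\rho. \tag{2.9}$$

*Proof.* We first show that
$$f^{-1}\operatorname{div}(fB\xi)-\xi\cdot D(L\psi)=\operatorname{tr}B^2+\nabla^2V(\xi,\xi)-D_{p_kp_l}A_{ij}\,w_{kl}\,\xi^i\xi^j, \tag{2.10}$$
where $V$ is differentiated with $y=Tx$ frozen. Both sides are independent of coordinates. At a given point $\bar x$ we may therefore use the coordinates $c_y(\cdot,\bar y)$, where $\bar y=T\bar x$. In them, $c_{x,y}(\cdot,\bar y)=I$, $V(\cdot,\bar y)=-\log f$, and $D_pA$ vanishes whenever $y=\bar y$. So at $\bar x$ we have $\Gamma=0$ and, because $DT=-w$,
$$D_k\Gamma^k_{ij}=-D_{p_kp_l}A_{ij}\,w_{kl}.$$
We obtain (2.10) by differentiating $(B\xi)^k=\xi^jD_j\xi^k+\Gamma^k_{ij}\xi^i\xi^j$ and $L\psi=\operatorname{div}\xi+\xi\cdot D\log f$.

Write $w$ as a sum of matrices $\eta\otimes\eta$. By (2.5), the last term of (2.10), with its sign, is at least $-C_0w(\xi,\xi)$. By (D), $\nabla^2V(\xi,\xi)\ge-(\xi\cdot V_x)^2/N$. By (2.3),
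$$\operatorname{tr}B^2\ge\frac{(L\psi+\xi\cdot V_x)^2}{n}\ge\frac{(\xi\cdot V_x)^2}{N}-\frac{(L\psi)^2}{N-n}.$$
Therefore
$$f^{-1}\operatorname{div}(fB\xi)\ge\xi\cdot D(L\psi)-C\big[(L\psi)^2+w(\xi,\xi)\big]. \tag{2.11}$$

On $\partial\Omega$ we differentiate $\xi\cdot Dd=0$ along $\xi$. This gives $B\xi\cdot\gamma=\nabla^2d(\xi,\xi)$, which is nonpositive by the $c$-convexity of $\Omega$. Multiplying (2.11) by $\omega$ and integrating by parts, we get
$$\int B\xi\cdot D\omega\,d\rho\le\int L\psi\,(\xi\cdot D\omega)\,d\rho+C\int\omega\big[(L\psi)^2+w(\xi,\xi)\big]\,d\rho .$$
On the other hand, the $BV$ vector field $f(\xi\cdot D\omega)\xi$ is tangent to $\partial\Omega$, and the singular part of its divergence is nonpositive. Hence
$$0\le\int\big[L\psi\,(\xi\cdot D\omega)+B\xi\cdot D\omega+\nabla^2\omega(\xi,\xi)\big]\,d\rho .$$
The last two inequalities give (2.9). ∎

**2.4. A weight function.** Let $0<h\le1$ and $\ell=2+|\log h|$. Define
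$$\omega'(x)=\inf_{y\ne y'}\frac{h+G(x,y)+G(x,y')}{|y-y'|^2},\qquad y,y'\in\overline{\Omega^*}.$$
Then $\kappa h\le\omega'\le C$. Only pairs with $|y-y'|^2\ge\kappa h$ matter, so the infimum is attained, and $\omega'$ is Lipschitz and semi-concave. At a point where $\omega'$ is twice differentiable, we apply (2.6) to a minimizing pair. Since $|y-y'|^{-2}\le\omega'/h$ and $|y-Tx|^2+|y'-Tx|^2\ge\frac12|y-y'|^2$, we find
$$\nabla^2\omega'\le\frac{2\omega'}h\,w-\kappa I .$$

By the uniform $c$-convexity of $\Omega$, there are constants $M$ and $d_0<1/(2M)$ such that $\nabla^2(d-Md^2)\le-\kappa I$ in $\{d\le d_0\}$. Choose $M'\ge1$ so large that $\omega''=M'(h+d-Md^2)$ exceeds $\sup\omega'$ on $\{d=d_0\}$. Let $\omega_h=\min(\omega',\omega'')$ in $\{d\le d_0\}$, and $\omega_h=\omega'$ elsewhere. Then $\omega_h$ is Lipschitz and semi-concave, and
$$\kappa h\le\omega_h\le C(h+d),\qquad \nabla^2\omega_h\le\frac{2\omega_h}h\,w-\kappa I\quad\text{a.e.} \tag{2.12}$$
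Taking $y'=Tx$ in the definition, we also have
$$\omega_h(x)\,|y-Tx|^2\le h+G(x,y)\qquad\text{for all }x,y. \tag{2.13}$$

**Lemma 3.** *If $\psi$ is smooth and $\xi=\xi_\psi$ is tangent to $\partial\Omega$, then*
$$\|\xi\|^2\le C\ell\int\omega_h(L\psi)^2\,d\rho+\frac Ch\int\omega_h\,w(\xi,\xi)\,d\rho. \tag{2.14}$$

*Proof.* Apply Lemma 2 to $\omega=\omega_h^{1-1/\ell}$. By (2.12), $\kappa\le\omega_h^{-1/\ell}\le C$. Hence $|\xi\cdot D\omega|\le C|\xi\cdot D\omega_h|$, and
$$-\nabla^2\omega(\xi,\xi)\ge\kappa|\xi|^2+\frac{\kappa}{\ell}\,\frac{(\xi\cdot D\omega_h)^2}{\omega_h}-\frac Ch\,\omega_h\,w(\xi,\xi).$$
The first term on the right of (2.9) is absorbed by the middle term here, at the cost of $C\ell\int\omega_h(L\psi)^2\,d\rho$. ∎

**2.5. A bound for the resolvent.** Consider the measure
$$\mu=(1+\operatorname{tr}w)\rho+\mathcal H^{n-1}|_{\partial\Omega},$$
whose total mass is at most $C$. Let $\lambda_h$ be the smooth solution of
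$$\lambda_h-hL\lambda_h=1+\operatorname{tr}w\ \ \text{in }\Omega,\qquad hf\,\xi_{\lambda_h}\cdot\gamma=1\ \ \text{on }\partial\Omega. \tag{2.15}$$
Equivalently,
$$\int\chi\lambda_h\,d\rho+h\,\mathcal E(\chi,\lambda_h)=\int\chi\,d\mu\qquad\text{for all smooth }\chi. \tag{2.16}$$
Taking $\chi=1$ gives $\int\lambda_h\,d\rho\le C$. By the comparison principle, $\lambda_h\ge1$ and $\lambda_{h/2}\le2\lambda_h$.

**Lemma 4.** *We have $\lambda_h\le C/\omega_h$ in $\Omega$. In particular $\lambda_h\le C/h$.*

*Proof.* Fix two distinct points $x_1,x_2\in\Omega$. By (2.7) and (2.8), the function
$$\frac Kh\,\big[K'+G(x_1,\cdot)+G(x_2,\cdot)\big]$$
is a supersolution of (2.15) for large constants $K,K'$. So $\lambda_h\le C/h$. By (2.12), this proves the lemma at points where $d\le h$.

Now let $d(x_0)>h$ and $y_0=Tx_0$. Put
$$Q(y)=|c_x(x_0,y)-c_x(x_0,y_0)|^2 .$$
We have $D_p^2\hat Q=2I$ when $x=x_0$, and therefore $D^2_p\hat Q\ge(1-C|x-x_0|^2)I$ in general. Also $|\xi_Q|\le C$, so (2.3) gives
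$$LQ\ge(1-C|x-x_0|^2)\operatorname{tr}w-C .$$
Consider
$$\Psi=K_1K+\frac1h\,\big[K\,G(x_0,\cdot)-Q\big],\qquad K=\frac{K_2}{\omega_h(x_0)} .$$
By (2.12), both $K$ and $Kd(x_0)$ are at least $\kappa K_2$. If the constant $K_2$ is large, then (2.13), (2.7) and (2.8) give, in this order,
$$\Psi\ge(K_1-1)K,\qquad -hL\Psi\ge\operatorname{tr}w-CK,\qquad hf\,\xi_\Psi\cdot\gamma\ge f\,(\kappa Kd(x_0)-C)\ge1 .$$
Hence $\Psi$ is a supersolution of (2.15) for a large constant $K_1$. It follows that $\lambda_h(x_0)\le\Psi(y_0)=K_1K$. ∎

**2.6. The linear estimate.**

**Lemma 5.** *Let $0<\varepsilon\le1/2$. Suppose that $z$ is smooth, $\int z\,d\rho=0$, and for all smooth $\psi$*
$$|\mathcal E(z,\psi)|\le\varepsilon\|\xi_\psi\|,\qquad |\mathcal E(z,\psi)|\le\|\psi\|. \tag{2.17}$$
*Then*
$$\|z\|\le C\varepsilon,\qquad \int|z|\,d\mu\le C\varepsilon|\log\varepsilon|^{3/2}. \tag{2.18}$$

*Proof.* Solve $-L\psi=z$ with $\xi_\psi\cdot\gamma=0$. By (2.4), $\mathcal E(\psi,\psi)\le C\|z\|^2$. Lemma 3 with $h=1$ then gives $\|\xi_\psi\|\le C\|z\|$. Hence $\|z\|^2=\mathcal E(z,\psi)\le C\varepsilon\|z\|$, which is the first estimate.

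For the second, let $s$ be smooth with $|s|\le1$. Let $\varphi_h$ solve (2.16) with $s\mu$ in place of $\mu$. By comparison, $|\varphi_h|\le\lambda_h$. The function
$$\psi_h=h\varphi_h-\tfrac h2\,\varphi_{h/2}$$
satisfies $L\psi_h=\varphi_h-\varphi_{h/2}$ and $\xi_{\psi_h}\cdot\gamma=0$. Thus
$$|\psi_h|\le2h\lambda_h,\qquad |L\psi_h|\le3\lambda_h. \tag{2.19}$$
We claim that
$$\|\xi_{\psi_h}\|^2\le C\ell. \tag{2.20}$$
Write $\psi=\psi_h$ and $\lambda=\lambda_h$, and put
$$J=\int\frac{w(\xi_\psi,\xi_\psi)}\lambda\,d\rho,\qquad J'=\int\frac{w(\xi_\lambda,\xi_\lambda)}\lambda\,d\rho .$$
Taking $\chi=\log\lambda$ in (2.16) and using $1\le\lambda\le C/h$, we get $hJ'\le C\ell$. By an integration by parts and (2.19),
$$J=-\int\frac{\psi L\psi}\lambda\,d\rho+\int\frac{\psi\,w(\xi_\psi,\xi_\lambda)}{\lambda^2}\,d\rho\le Ch+2h\sqrt{JJ'} .$$
Therefore $J\le Ch\ell$. By Lemmas 3 and 4 and (2.19),
$$\|\xi_\psi\|^2\le C\ell\int\lambda\,d\rho+CJ/h,$$
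which proves (2.20).

Let $h_0$ be a power of $1/2$ with $\varepsilon^2/2<h_0\le\varepsilon^2$. Then
$$\int zs\,d\mu=\int z\varphi_1\,d\rho+\sum_{h=1,\frac12,\dots,2h_0}\mathcal E(z,\psi_h)+h_0\,\mathcal E(z,\varphi_{h_0}).$$
The first term is at most $C\varepsilon$, since $|\varphi_1|\le C$. The sum has at most $C|\log\varepsilon|$ terms, and by (2.17) and (2.20) each is at most $C\varepsilon|\log\varepsilon|^{1/2}$. The last term is at most $h_0\|\lambda_{h_0}\|\le Ch_0^{1/2}\le C\varepsilon$. Taking the supremum over $s$ completes the proof. ∎

**2.7. Proof of Theorem 1.** We pass from potentials to mappings by an inequality in one variable.

**Lemma 6.** *Let $U_0,U_1$ be strictly convex $C^1$ functions on a compact interval $I$, with $|U_i'|<R$. Let $U_i^*(p)=\max_{x\in I}(px-U_i(x))$. Then*
$$\int_I|U_1'-U_0'|^2\,dx\le4\int_{-R}^R|U_1^*-U_0^*|\,dp. \tag{2.21}$$

*Proof.* The functions $X_i=(U_i^*)'$ are continuous and nondecreasing, and they agree for $|p|\ge R$. Computing in two ways the volume of $\{(x,p,q):U_0'(x)<p<q<U_1'(x)\}$, we get
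$$\frac12\int_I\big[(U_1'-U_0')^+\big]^2dx=\iint_{p<q}(X_0(p)-X_1(q))^+\,dp\,dq .$$
Let $H=U_0^*-U_1^*$. On $[p,q]$ we have $H'\ge X_0(p)-X_1(q)$. So if the integrand on the right is positive, then $[p,q]$ lies in a component $J$ of $\{H'>0\}$, and the integrand is at most $H'(\frac{p+q}2)$. The contribution of $J$ is therefore at most
$$2\int_JH'(r)\operatorname{dist}(r,\partial J)\,dr\le2\int_J|H| .$$
Summing over $J$, and doing the same for $\{H'<0\}$, we obtain (2.21). ∎

We now regularize the targets. Assume $0\in\Omega^*$, and let $S$ be a random variable whose density $k$ is the square of a function in $C^\infty_c(\Omega^*)$. If $Y$ has law $\nu$ and is independent of $S$, let $\nu^\tau$ be the law of $(1-\tau)Y+\tau S$.

Suppose that $W_2(\nu_0,\nu_1)\le\varepsilon\le1/2$ and $\tau_0,\tau_1\in[\varepsilon/2,\varepsilon]$. We claim that the potentials $\tilde u_0,\tilde u_1$ of $\nu_0^{\tau_0},\nu_1^{\tau_1}$ satisfy
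$$\|\tilde u_0-\tilde u_1\|\le C\varepsilon,\qquad \|D\tilde u_0-D\tilde u_1\|^2\le C\varepsilon|\log\varepsilon|^{3/2}. \tag{2.22}$$

Let $(Y_0,Y_1)$ be an optimal coupling for $W_2$, independent of $S$. For $0\le t\le1$ put $\tau_t=(1-t)\tau_0+t\tau_1$ and
$$Z_t=(1-\tau_t)\big[(1-t)Y_0+tY_1\big]+\tau_tS .$$
Then $Z_t\in\Omega^*$ and $\mathbb E|\dot Z_t|^2\le C\varepsilon^2$. The density $\tilde g_t$ of $Z_t$ is smooth in $(t,y)$. For small $\theta>0$ let
$$g_t=(1-\theta)\tilde g_t+\theta/|\Omega^*|,$$
and let $u^t,T^t$ be the potential and the mapping for this target. They are smooth in $t$ by the implicit function theorem, since the linearized problem is the Neumann problem for $L$.

Let $z=\partial_tu^t$, which has mean zero. Differentiating the identity $\int\psi(T^tx)\,d\rho=\int\psi g_t$ and using (1.2) and (2.1), we find
$$-\mathcal E(z,\psi)=\int\psi\,\partial_tg_t\,dy. \tag{2.23}$$
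By an integration by parts in $S$, the right side equals
$$(1-\theta)\,\mathbb E\big[D\psi(Z_t)\cdot\dot Z_t\big]=-\frac{1-\theta}{\tau_t}\,\mathbb E\big[\psi(Z_t)\,(\dot Z_t\cdot D\log k(S)+n\dot\tau_t)\big].$$
Here $|\dot Z_t|\le|Y_1-Y_0|+C\varepsilon$ and $\int|Dk|^2/k<\infty$. The Schwarz inequality, applied to each of the two expressions, shows that $z/C$ satisfies (2.17). Thus (2.18) holds for every $t$, with $\mu=\mu_t$ the measure associated with $u^t$. In particular $\|u^1-u^0\|\le C\varepsilon$.

Let $I$ be a chord of $\Omega$ parallel to the $x_i$-axis. For a large constant $C_1$, the restrictions $U_t$ of $C_1x_i^2-u^t$ to $I$ satisfy
$$1\le U_t''\le C(1+\operatorname{tr}w),\qquad |U_t'|<R,$$
with $R$ a fixed constant. The derivative $\partial_tU^*_t(p)$ is the value of $z$ at the point where the maximum defining $U_t^*(p)$ is attained. Hence
$$\int_{-R}^R|\partial_tU_t^*|\,dp\le\int_I|z|\,U_t''\,dx_i+2R\sum_{\partial I}|z| .$$
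We integrate over $t$ and over all such chords, and apply Lemma 6. This gives
$$\|Du^1-Du^0\|^2\le C\int_0^1\!\!\int|\partial_tu^t|\,d\mu_t\,dt. \tag{2.24}$$
By (2.18), the right side is at most $C\varepsilon|\log\varepsilon|^{3/2}$.

When the targets converge weakly, the normalized potentials converge uniformly, and by semi-concavity their gradients converge in $L^2$. Letting $\theta\to0$, we obtain (2.22).

To finish, let $\varepsilon=W_2(\nu_0,\nu_1)$. We may assume $0<\varepsilon\le1/2$. Apply (2.22) to the pair $\nu_0^\varepsilon,\nu_1^\varepsilon$. Apply it also, with $\varepsilon_j=2^{-j}\varepsilon$ in place of $\varepsilon$, to the pairs $\nu_i^{\varepsilon_j},\nu_i^{\varepsilon_{j+1}}$, for $i=0,1$ and $j\ge0$. Summing the resulting series, we see that (2.22) holds for $u_0,u_1$ themselves. Since $|T_0-T_1|\le C|Du_0-Du_1|$, Theorem 1 is proved. ∎

**2.8. Proof of Theorem 2.** Part (i) follows the idea of the example in [G]. Let $\nu_0=\frac12(\delta_{y_0}+\delta_{y_1})$, with $y_0\ne y_1$ in $\Omega^*$. The preimages of the two points are separated by a level set $\Sigma$ of $c(\cdot,y_0)-c(\cdot,y_1)$. By (A1), $\Sigma$ is a smooth hypersurface, and there is a vector $e$ such that $e\cdot c_y(\cdot,y_1)$ is not constant on $\Sigma$. Move $y_1$ to $y_1+\varepsilon e$. Whatever the new level is, the interface moves by at least $\kappa\varepsilon$ near one of two fixed points of $\Sigma$. So $\|T_0-T_1\|^2\ge\kappa\varepsilon$, while $W_2\le C\varepsilon$.

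Part (ii) is suggested by the three-atom example of [O]. We construct a thin slab which is sent to a set of dimension $n-2$, and then translate this set.

*Step 1. The construction.* Take $c_y(\cdot,y_0)$ and then $c_x(x_0,\cdot)$ as coordinates, centred at $x_0$ and $y_0$. After subtracting from $c$ a function of $x$ and a function of $y$, and making a linear change, we have
$$c(x,y)=x\cdot y+O(|x|^2|y|^2),\qquad c_{x_1x_1y_ny_n}(0,0)>0 .$$
Let $\Omega^*=B_{2\delta}$ and $\Omega=B_r$, where first $\delta$ and then $r$ is fixed small. Put
$$u^\circ(x)=\min\{c(x,y)+\tfrac12|y|^2:\ y\in\overline{\Omega^*},\ y_1=y_n=0\},\qquad u^\pm=u^\circ\mp\delta x_n-x_n^2 .$$
These functions are smooth. Let $T^\circ,T^\pm$ be the maps associated with them by (1.2). Then
$$T^\circ x=-(0,x_2,\dots,x_{n-1},0)+O(|x|^3),\qquad T^\pm0=\mp\delta e_n .$$
At the origin, the matrix $A(x,Du^\pm)-D^2u^\pm$ equals
$$\operatorname{diag}(0,1,\dots,1,2)+\tfrac12\delta^2c_{xxy_ny_n}(0,0)+O(\delta^3),$$
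which is positive definite. So for small $r$ the three sets $T^j(\overline\Omega)$, $j\in\{+,\circ,-\}$, are disjoint subsets of $\Omega^*$, and
$$c(x,T^jx')-c(x',T^jx')-u^j(x)+u^j(x')\ \asymp\ |T^jx-T^jx'|^2\qquad(x,x'\in\overline\Omega). \tag{2.25}$$
For $j=\pm$ this follows from uniform convexity in $x$. For $j=\circ$ it follows from the uniform convexity of $c(x,y)+\frac12|y|^2$ in $y$. From now on, constants may depend on $\delta$, $r$ and $f$.

For small $a>0$ let
$$u_0=\min(u^+,\,u^\circ-a,\,u^-),$$
and let $\Omega^+,\Omega^\circ,\Omega^-$ be the sets on which the three functions attain the minimum. The set $\Omega^\circ=\{\delta|x_n|+x_n^2<a\}$ is a slab of width comparable to $a$. Let $T_0=T^j$ on $\Omega^j$, and let $\nu_0$ be the image of $\rho$ under $T_0$. By (2.25), $T_0$ is optimal, with potential $u_0$ up to a constant. Moreover the corresponding function $F$ satisfies
$$F(x,y)\asymp|y-T_0x|^2\qquad\text{for }x\in\Omega^j,\ y\in T^j(\Omega^j). \tag{2.26}$$
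Let $\nu_1$ be obtained from $\nu_0$ by translating its part on $T^\circ(\Omega^\circ)$ by $ae_1$. Then $W_2^2(\nu_0,\nu_1)\le Ca^3$. It remains to prove that $\|T_0-T_1\|^2\ge\kappa a$.

*Step 2. An upper bound for the change of potential.* Let $R$ be $T_1$ followed by the inverse of this translation, so that $R$ sends $\rho$ to $\nu_0$. Let $E$ be the union over $j$ of the sets $\{x\in\Omega^j:Rx\notin T^j(\Omega^j)\}$. Since $|T_0-T_1|\ge\kappa$ on $E$, it suffices to derive a contradiction from $\rho(E)\le\theta a$, when $\theta$ and $a$ are small.

Let $\beta(x,y)=c(x,y+ae_1)-c(x,y)$ for $y\in T^\circ(\Omega^\circ)$, and $\beta=0$ otherwise. Put $J=\int_{\Omega\setminus E}|R-T_0|^2\,d\rho$. We use (2.26), and then the optimality of $T_1$ against $T_0$ followed by the translation. This gives
$$\kappa J\le\int\big[c(x,Rx)-c(x,T_0x)\big]d\rho\le\int\big[\beta(x,T_0x)-\beta(x,Rx)\big]d\rho\le C\theta a^2+Ca^{3/2}J^{1/2}.$$
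Hence $J\le Ca^2(\theta+a)$. Let $z=u_1-u_0$, normalized to have mean zero. By the trace inequality on the hyperplanes $\{x_n=\text{const}\}$,
$$\frac1a\int_{\Omega^\circ}|z|\le C\int_\Omega|Dz|\le C\int_\Omega|T_1-T_0|\le Ca\sqrt{\theta+a}. \tag{2.27}$$

*Step 3. A lower bound.* For $x\in B_{r/2}$, let $x'$ be the point with $x_1'=x_1-r/4$, $x_n'=x_n$ and $T^\circ x'=T^\circ x$. The map $x\mapsto x'$ is $C^1$-close to a translation, and it sends $\Omega^\circ\cap B_{r/2}$ into $\Omega^\circ$. We have
$$u_1(x')-u_1(x)\le c(x',T_1x)-c(x,T_1x).$$
So for a.e. $x\in(\Omega^\circ\cap B_{r/2})\setminus E$,
$$z(x')-z(x)\le\beta(x',Rx)-\beta(x,Rx)+F(x',Rx)\le-\kappa a+C|Rx-T_0x|^2 .$$
Here we used (2.26) and the fact that $a^{-1}D_x\beta$ is close to $e_1$. This set of points $x$ has measure at least $\kappa a$. Averaging over it and using (2.27), we obtain
$$\kappa a\le Ca\sqrt{\theta+a}+CJ/a\le Ca\sqrt{\theta+a},$$
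which is false for small $\theta$ and $a$. ∎

**2.9. Remarks.** We first give the estimate in the other Wasserstein distances.

**Corollary 1.** *Under the hypotheses of Theorem 1, for $1\le p\le2$,*
$$\|T_0-T_1\|\le C\,W_p^{p/(p+2)}\,[\log(2+1/W_p)]^{3/4}.$$

*Proof.* We first show that
$$\|T_0-T_1\|^2\le C\,|\nu_0-\nu_1|(\overline{\Omega^*}). \tag{2.28}$$
The regularization of §2.7 does not increase total variation, so we may assume that the targets have smooth positive densities. We join them linearly. With $s$ and $\varphi_1$ as in Lemma 5, solve
$$-L\psi=\varphi_1-\int\varphi_1\,d\rho,\qquad \xi_\psi\cdot\gamma=0,$$
where $\psi$ has median zero. Since $|\varphi_1|\le C$, the De Giorgi–Stampacchia iteration based on (2.4) gives $|\psi|\le C$. By (2.23),
$$\int zs\,d\mu=\mathcal E(z,\varphi_1+\psi)\le C\int|g_1-g_0| .$$
Now (2.28) follows from (2.24).

Next let $(Y_0,Y_1)$ be an optimal coupling for $W_p$, and put $\tau=W_p^{p/(p+2)}$. Let $\nu'$ be the law of the variable which equals $Y_1$ if $|Y_1-Y_0|\le\tau$, and $Y_0$ otherwise. Then $W_2(\nu_0,\nu')\le\tau^2$ and $|\nu'-\nu_1|(\overline{\Omega^*})\le2\tau^2$. It remains to apply (1.4) and (2.28). ∎

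For $p=1$ the exponent is $1/3$. In the example of Theorem 2(ii) we have $W_1\le Ca^2$, so there no exponent above $1/4$ is possible.

The far field reflector problem is an optimal transportation problem with cost $c=-\log(1-x\cdot y)$ on $S^n$ [W], and this cost satisfies (A1)–(A3) [L2]. The map $c_y(\cdot,y)$ is the stereographic projection from $y$. It sends caps not containing $y$ to balls, and the surface measure to a multiple of $(1+|q|^2)^{-n}dq$. Thus (D) holds with $N=2n$, and we obtain the following.

**Corollary 2.** *Let $\Omega,\Omega^*$ be spherical caps with disjoint closures, and let $\rho$ be uniform on $\Omega$. Then (1.3) and (1.4) hold for the reflector cost and all distributions of light on $\overline{\Omega^*}$.*

The method also applies to the squared distance on the sphere.

**Corollary 3.** *Let $c=\frac12\operatorname{dist}^2$, and let $\rho$ be the normalized volume.*

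*(i) On $S^n$, the estimates (1.3) and (1.4) hold with $C=C(n,\sigma)$ for all targets whose $W_2$-distance from every Dirac mass is at least $\sigma>0$.*

*(ii) On any spherical space form other than $S^n$, they hold for all targets.*

*Proof.* Part (ii) follows from (i) by lifting, since measures invariant under a nontrivial free action stay away from the Dirac masses. For (i) we repeat §§2.1–2.7 with the boundary terms omitted and $\omega_h=\omega'$. Smoothness for smooth positive targets is proved in [L2]. The following points need to be checked.

*(a) The graph of $T$ stays away from the cut locus.* Suppose that $F(-y,y)=F(x',y')=0$. Put $a=\operatorname{dist}(y,y')$ and $b=\operatorname{dist}(x',y)$. The inequality $F(-y,y')+F(x',y)\ge0$ gives
$$\pi^2+(b-a)^2\le(\pi-a)^2+b^2,$$
that is, $a(\pi-b)\le0$. So $\nu=\delta_y$. By compactness there is $r_0>0$ such that $\operatorname{dist}(x,Tx)\le\pi-r_0$ for all targets at distance at least $\sigma/2$ from the Dirac masses. Hence all coefficients evaluated on the graph are uniformly bounded.

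*(b) Conditions (D) and (2.5).* The density $(\sin|q|/|q|)^{n-1}$ is log-concave, which gives (D). In normal coordinates, for $|p|<\pi$,
$$A(x,p)(\xi,\xi)=|\xi|^2-2\sum_{k\ge1}\frac{|\xi\wedge p|^2}{D_k},\qquad D_k=k^2\pi^2-|p|^2 .$$
The second derivative of $|\xi\wedge p|^2/D_k$ in the direction $\eta$ is
$$\frac2{D_k}\Big|\xi\wedge\eta+\frac{2\,p\cdot\eta}{D_k}\,\xi\wedge p\Big|^2+\frac{2|\xi\wedge p|^2|\eta|^2}{D_k^2}.$$
This is nonnegative, in agreement with [KM2]. For $k=2$ it is continuous on $\{|p|\le\pi\}$, and positive for nonzero $\xi\perp\eta$. So (2.5) holds uniformly for $|p|<\pi$.

*(c) The barriers.* By (a) and (b), the inequalities (2.6) and (2.7) hold except at an antipodal point. The barrier is semi-concave and has a conical singularity there, so no smooth function touches it from below. Such points therefore affect neither (2.12) nor the comparisons in Lemma 4. In that lemma we multiply $Q$ by a cut-off function which vanishes near $-x_0$ and equals $1$ outside $B_{r_0/2}(-x_0)$. By (a), this changes $LQ$ only where $\operatorname{dist}(x,x_0)\ge r_0/2$, so the lower bound for $LQ$ persists.

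*(d) The path.* Take $Z_t=R_t\exp_{Y_0}(\tau_tS)$. Here the rotations $R_t$ carry $Y_0$ to $Y_1$ along a minimizing geodesic at constant speed, and the density of $S\in T_{Y_0}S^n$ is the square of a fixed radial bump function. Then $|\dot Z_t|\le\operatorname{dist}(Y_0,Y_1)+C\varepsilon$. Given $(Y_0,Y_1)$, the density $k_t$ of $Z_t$ is the square of a bump function of radius comparable to $\tau_t$, centred at $R_tY_0$. Hence
$$\int\frac{(\partial_tk_t)^2}{k_t}\le C\varepsilon^{-2}\operatorname{dist}^2(Y_0,Y_1)+C .$$
These two bounds give (2.17). For small $\varepsilon$ and $\theta$, the path stays at distance at least $\sigma/2$ from the Dirac masses.

*(e) The estimate (2.24).* We apply Lemma 6 in finitely many coordinate cubes. After averaging over the size of each cube, the boundary terms are bounded by $C\int|z|\,d\rho$. ∎

*Remark.* The strict inequality in (A3) is not needed for (1.3). Keep the other hypotheses of Theorem 1, but assume only that $A''(\xi,\eta)\le C_0(\xi\cdot\eta)^2$. This holds for the quadratic cost and for all costs of nonnegative cross-curvature. Let $\bar u$ be the potential for the uniform target. The proof of (2.6) shows that, for a large constant $K$, the positive function
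$$\omega=K-e^{-C_0(\bar u-u)}$$
satisfies $\nabla^2\omega\le Cw-\kappa I$. Lemma 2 then gives $\|\xi_\psi\|^2\le C\|L\psi\|^2+C\mathcal E(\psi,\psi)$, which is all that was used for (1.3). By the interpolation inequality for convex functions in [DM],
$$\|Du_0-Du_1\|\le C\|u_0-u_1\|^{1/3},$$
so (1.5) holds with $\alpha=1/3$. Thus the exponent found in [O] for the quadratic cost is valid for this whole class, and (A3) raises it to any number below $1/2$.
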